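# Dynamical arrest of lattice fermions derived from the Hubbard dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the dynamical arrest of a trapped Fermi gas from the unitary evolution of the three-dimensional Hubbard model. Schmidt *et al.*, arXiv:1205.4031, proposed this effect and extracted the point of arrest from measured radii. For a large, weakly interacting cloud, and to leading order in $J/k_BT$, we obtain the radius after any smooth ramp without free parameters. We prove that interactions can freeze the cloud during a ramp that the ideal gas follows adiabatically. The key step is a proof of the linearized quantum Boltzmann equation at infinite temperature, valid at every filling and for arbitrarily many collision times.

*Introduction—* Preparing a cold lattice gas requires the atoms to redistribute over the trap while the lattice is raised. Hackermüller *et al.* measured the resulting cloud size for interacting fermions [1]. Schmidt *et al.* found that, at strong interactions, the measured clouds are larger than adiabatic dynamical mean-field theory predicts [2]. They attributed this to the slow transport seen in Ref. [3], and modeled it by freezing the cloud at a critical lattice depth fitted to each measurement. The dynamics itself was not calculated.

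Later simulations in one dimension identified density redistribution as a main source of heating during loading [4]. In higher dimensions, transport under a force has been described by assuming a Boltzmann equation [3,5,6].

Deriving that equation is a long-standing problem [7]. The closest rigorous result is due to Madsen *et al.* [8], who build on Ref. [9]. They obtain the damping of the single-particle correlation function of spinless fermions at finite temperature, in dimension at least four and for short kinetic times. Arrest requires more: the current correlation with the full collision operator, in three dimensions, over many collisions, and with time-dependent parameters. Long-time derivations exist for classical particles and waves [10,11], but we know of none for interacting lattice fermions at kinetic times.

In this Letter we give such a derivation at infinite temperature and use it to solve the ramp problem. The arrest hypothesis becomes a theorem in this regime, and the critical lattice depth becomes a computed quantity.

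*Model and Method—* We set $\hbar$ and the lattice spacing to one and consider

$$H(t)=JK+UD+V,\qquad D=\sum_x n_{x\uparrow}n_{x\downarrow},\qquad V=\sum_{x\sigma}V_xn_{x\sigma}.$$

Here $K$ is nearest-neighbor hopping with dispersion $e(k)=-2\sum_{j=1}^3\cos k_j$. The ramp is given by $C^1$ functions

$$J=J(\tau)>0,\qquad U=\lambda u(\tau),\qquad \tau=\lambda^2t\in[0,\tau_f],$$

where $\tau_f$ is arbitrary. Subscripts $0$ and $f$ denote initial and final values. The trap and the inverse temperature scale as

$$V_x=\lambda^2L\,w(x/L),\qquad w(r)=w_0(r_1^2+r_2^2+\gamma^2r_3^2),\qquad \beta=\frac{b}{\lambda^2L}.$$

The sites $x/L$ lie in a fixed, arbitrarily large cube, over which all $r$ integrals run. The initial state is $\rho\propto e^{-\beta H(0)+\alpha N}$.

We take $L\to\infty$ and then $\lambda\to0$. This keeps the entropy per particle finite and selects the leading order in $\beta J$. The local filling per spin, its variance, and the force are

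$$n=\frac1{1+e^{bw-\alpha}},\qquad \chi=n(1-n),\qquad F=-\nabla w .$$

As in Refs. [1,2], the squared radius $R^2$ is proportional to $\langle V\rangle/\langle N\rangle$. At fixed entropy and particle number, the first law gives $d\langle V\rangle=-J\,d\langle K\rangle-U\,d\langle D\rangle$. To leading order $\langle K\rangle=-12\beta JL^3\int\chi$, and the $U$ term is smaller by $\lambda^2$. The adiabatic change is therefore

$$\Delta\langle V\rangle_{\rm ad}=6\beta L^3(J_f^2-J_0^2)\int\chi\,d^3r .\tag{1}$$

For $J_f\neq J_0$, let $Q$ be the limit of $\Delta R^2/\Delta R^2_{\rm ad}$. An adiabatic cloud has $Q=1$ and a frozen one has $Q=0$.

Momentum integrals are normalized to one. The linearized collision operator is defined by

$$\langle\phi,\mathcal C\phi\rangle=\frac\pi2\int dk_1dk_2dk_3\;\delta(\Delta e)\,|\Delta\phi|^2 ,\tag{2}$$

where $\Delta\phi=\phi(k_1)+\phi(k_2)-\phi(k_3)-\phi(k_1+k_2-k_3)$. Appendix B shows that $\mathcal C$ is bounded, has kernel $\mathrm{span}\{1,e\}$, and has a spectral gap. Hence

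$$c_*=\langle\partial_1e,\mathcal C^{-1}\partial_1e\rangle$$

is a finite positive number. We write $\kappa=\chi u^2/J$.

Our method treats operators as vectors in a Fock space [12], in which the interaction splits one fermion operator into three [13]. We construct an approximate solution in which only the three products of a single splitting recombine. Dispersive estimates show that its residual is small, and unitarity prevents the error from growing. The use of an invariant measure to reach long times follows the spirit of Ref. [10].

*Results—* We begin with a homogeneous gas under a force, on a periodic lattice of side $\ell$:

$$H_F(t)=J(\tau)\sum_{k\sigma}e(k+F\tau)\,n_{k\sigma}+\lambda u(\tau)D .$$

Let $\omega$ be the infinite-temperature state with filling $n\in(0,1)$, and set $f[\phi]=\sum_{k\sigma}\phi(k)(n_{k\sigma}-n)$. We exclude exact Bloch revivals in all three directions at once:

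$$\max_j\Big|\int_{\tau'}^{\tau}J(s)\,e^{iF_js}ds\Big|>0\qquad\text{for all }0\le\tau'<\tau\le\tau_f.\tag{3}$$

This holds for $F=0$ and for almost every $F$ (Appendix C).

**Theorem 1.** *Assume (3). For real trigonometric polynomials $\phi,\phi'$ and $0\le\tau'\le\tau\le\tau_f$,*

$$\lim_{\lambda\to0}\lim_{\ell\to\infty}\ell^{-3}\,\omega\big(f[\phi'](\tau/\lambda^2)\,f[\phi](\tau'/\lambda^2)\big)=2\chi\,\langle\phi',\mathcal S(\tau,\tau')\phi\rangle .$$

*Here $\mathcal S$ is the propagator of $\partial_\tau\phi=-\kappa\,\mathcal C_\tau\phi$, and $\mathcal C_\tau$ is (2) with $e(k)$ replaced by $e(k+F\tau)$.*

One consequence is that the infinite-temperature Drude weight tends to zero as $U\to0$, although it is positive at $U=0$. Indeed, by the spectral theorem it is bounded by the mean square of the current averaged over any time window. By Theorem 1 and $c_*<\infty$, that bound tends to a quantity of order $1/\tau_f$, and $\tau_f$ is arbitrary.

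Next we return to the trap.

**Theorem 2.** *At each position $r$, let $\phi$ solve*

$$\partial_\tau\phi+F\cdot\nabla_k(\phi-Je)=-\kappa\,\mathcal C\phi,\qquad\phi(0)=J_0e,\tag{4}$$

*and set $\Theta=\langle e,\phi\rangle/6$. Then*

$$Q=\frac{2\int d^3r\,\chi\int_0^{\tau_f}J\,\dot\Theta\,d\tau}{(J_f^2-J_0^2)\int d^3r\,\chi}.\tag{5}$$

The function $\Theta$ is the hopping to which the local kinetic energy has adapted. The step model of Ref. [2] amounts to setting $\Theta=J$ until $J$ reaches a critical value $J_c$, and holding $\Theta$ constant afterwards. Equation (5) thus determines the fitted parameter:

$$J_c^2=J_0^2-Q\,(J_0^2-J_f^2).$$

Band structure converts $J_c$ into a lattice depth.

To quantify the arrest, we define

$$\Gamma=\frac{c_*|F|^2J}{6\chi u^2},\qquad \mathcal A(r)=\int_0^{\tau_f}\Gamma\,d\tau=\frac{c_*|\nabla V_x|^2}{6\chi}\int\frac{J}{U^2}\,dt .$$

**Theorem 3.** *Let $J$ be nonincreasing with $J_f<J_0$, and let $u$ have no zeros.*

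*(a) For every such ramp,*

$$0\le Q\le\frac{2\int\chi\,\min\{1,\mathcal A\}\,d^3r}{\int\chi\,d^3r}.\tag{6}$$

*(b) A subsequent hold of any kinetic duration changes $Q$ by at most $4J_f/(J_0+J_f)$.*

*(c) Stretch the ramp in time by $1/\varepsilon$ and multiply $u^2$ by $1/\varepsilon$, which leaves $\mathcal A$ fixed. As $\varepsilon\to0$, $Q$ converges to (5), with $\Theta$ solving*

$$\dot\Theta=-\Gamma\,(\Theta-J),\qquad\Theta(0)=J_0.\tag{7}$$

*(d) For $u\equiv0$, the same stretching gives $Q\to1$.*

Parts (a) and (d) together prove interaction-induced arrest. One first chooses a ramp slow enough that the ideal gas has $Q$ close to one. Increasing $|u|$ on that same ramp then drives $Q$ to zero, for either sign of the interaction. By (b), waiting in a deep lattice does not repair the radius.

Strong correlations are therefore not needed for arrest. Collisions only have to be fast compared with the drive exerted by the trap. A relaxation rate proportional to the squared force times the collision time is familiar from Boltzmann treatments of tilted lattices [5,6]. Here it follows from the Hamiltonian.

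Equation (7) is solvable for a ramp $J=J_0e^{-t/t_0}$ at constant $U$. It becomes

$$\frac{d\Theta}{dJ}=\frac{\Theta-J}{J_*},\qquad J_*=\frac{6\chi U^2}{c_*|\nabla V_x|^2t_0},$$

so that $\Theta=J+J_*\big(1-e^{(J-J_0)/J_*}\big)$. For $J_f\to0$, Eq. (5) gives

$$J_c^2=\frac{1}{\int\chi}\int d^3r\;\chi\;2J_*\Big[J_0-J_*\big(1-e^{-J_0/J_*}\big)\Big].$$

The center of the cloud freezes first and the dilute wings last. Where $J_*\ll J_0$, the local value of $J_c$ is close to $\sqrt{2J_0J_*}$. It lies well above $J_*$, the hopping at which relaxation becomes slower than the ramp. A step fit can therefore place the arrest too early.

*Conclusion—* We proved the linearized quantum Boltzmann equation for the three-dimensional Hubbard model at infinite temperature, on arbitrary kinetic time intervals. From it we obtained the cloud radius after a lattice ramp, a bound that establishes arrest, and the critical depth.

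The theorems concern weak coupling and leading order in $\beta J$. They do not cover the finite temperatures of Ref. [8], and they are not a quantitative theory of the strongly interacting data of Ref. [1]. In particular, at fixed particle number and entropy, $\mathcal A$ scales as the squared trap strength divided by $U^2$. The near independence of the trap reported in Ref. [2] thus does not hold in our regime.

---

*Appendix A: Proof of Theorem 1—* It suffices to take $\tau'=0$. Put $t_f=\tau_f/\lambda^2$ and $\Lambda=\log(1/\lambda)$. Since $\ell\to\infty$ first, we use infinite-lattice bounds on one-particle kernels and replace momentum sums by integrals. No constant depends on $\ell$. The outer limit $\ell\to\infty$ of the correlation exists by the Lieb–Robinson bound stated in Appendix C.

**1. Operator Fock space.** Give number-conserving operators the inner product $\omega(O^\dagger O')$. The evolution $i\dot v=[H_F,v]$ is unitary for this product.

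Let $\delta n=c^\dagger c-n$. Products over modes of $1,c,c^\dagger,\delta n$ are orthogonal. Count $c$ and $c^\dagger$ as one *letter* each and $\delta n$ as two. A number-conserving product of $m$ letters then has squared norm $\chi^{m/2}$. These operators form the neutral sector of a fermionic Fock space with four letter types per site. We write $v_m$ for the $m$-letter component of $v$.

Replacing $D$ by $\sum_x\delta n_{x\uparrow}\delta n_{x\downarrow}$ does not change the evolution. On one mode, $[\delta n,\cdot]$ acts as the letter charge $q$, which is $+1$ for $c^\dagger$ and $-1$ for $c$. Also

$$\tfrac12\{\delta n,\cdot\}=\sqrt\chi\,(p+p^\dagger)+(\tfrac12-n)\,\hat m,$$

where $p^\dagger$ creates both letters of the mode and $\hat m$ counts letters. For commuting $a,b$ we have $2[ab,O]=[a,\{b,O\}]+[b,\{a,O\}]$. Therefore

$$[H_F,\cdot]=\mathcal L_0+\lambda u\,(A+A^\dagger+W),$$

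$$A^\dagger=\sqrt\chi\sum_{x\sigma}q_{x\sigma}\,p^\dagger_{x\bar\sigma},\qquad W=(\tfrac12-n)\sum_{x\sigma}q_{x\sigma}\,\hat m_{x\bar\sigma}.$$

Here $\mathcal L_0$ propagates each letter freely, and $A^\dagger$ splits one letter into three on the same site. The term $W$ is an on-site pair potential, and it vanishes on neutral two-letter states.

We use wave functions of labeled letters. Passing to second quantization costs factors polynomial in $m$. We denote by $P$ any projector that fixes the relative position of two letters, and by $T$ any projector that fixes the relative positions of three.

**2. Dispersion.** In Steps 2 and 3, $\lesssim$ hides powers of $\Lambda$.

The one-letter propagator $G(t,s)$ has modulus $\prod_j|\mathsf J_{x_j}(2|Z_j|)|$, where $\mathsf J$ is the Bessel function and $Z_j=\int_s^tJe^{iF_j\lambda^2t'}dt'$. We use the standard bounds

$$\sup_x|\mathsf J_x(z)|\le C(1+z)^{-1/3},\qquad\sum_x\mathsf J_x(z)^4=\int_0^{2\pi}\frac{d\theta}{2\pi}\,\mathsf J_0\big(2z\sin\tfrac\theta2\big)^2\le\frac{C\log(2+z)}{1+z}.$$

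With $d(t,s)=\prod_j(1+|Z_j|)^{-1/3}$, they give

$$\|G\|_\infty\lesssim d,\qquad\|G\|_4^2\lesssim d^{3/2}.$$

The interval $[0,t_f]$ splits into $O(1)$ pieces on each of which a fixed real projection of $Z_j$ is monotone in $s$, with slope bounded below. Hence $\int(1+|Z_j|)^{-1}ds\le C\Lambda$. Hölder's inequality then bounds $\int d\,ds$.

The ratio $|Z_j|/|t-s|$ is a continuous function of the kinetic times and equals $J$ on the diagonal. So (3) and compactness give $d\le C(1+|t-s|)^{-1/3}$. Altogether,

$$\int d\,ds\lesssim1,\qquad\int_{|t-s|\ge S}d^{3/2}ds\lesssim(1+S)^{-1/6}.\tag{A1}$$

Let $E_3$ propagate the three letters constrained by $T$. Then

$$\|PE_3T\|,\ \|TE_3P\|\lesssim d^{3/2}\qquad\text{if $P$ joins two of these letters},\tag{A2}$$

$$\|TE_3P\|\lesssim d\qquad\text{if $P$ joins one of them to a fourth letter}.\tag{A3}$$

For (A2), remove the propagator of the third letter, which is a contraction. That letter then records the initial site, so the squared norm is at most $\sup_z\sum_x|G(x)G(x+z)|^2\le\|G\|_4^4$. The second bound in (A2) is the adjoint statement.

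For (A3), remove the propagators of the other two letters. The initial and final sites of the remaining letter are then fixed by the positions of the others, which leaves a factor at most $\|G\|_\infty$.

Since $T\le P$, (A2) also bounds $TE_3T$. The Schur test and (A1) yield a smoothing estimate of Kato type [14]:

$$\Big\|\int E_3(t,s)\,T\,h(s)\,ds\Big\|^2\lesssim\int\|h(s)\|^2ds.\tag{A4}$$

Equations (A2)–(A4) remain valid if $G$ is multiplied in momentum space by a damping factor of modulus at most one whose kernel is bounded in $\ell^1$.

**3. A bound on the exact solution.** We claim that every normalized solution $v$ satisfies

$$X_m:=\sup_T\Big(\int_0^{t_f}\|Tv_m(t)\|^2dt\Big)^{1/2}\le(m\Lambda)^C.\tag{A5}$$

In this step $B_m$ denotes any quantity bounded by $(m\Lambda)^C$.

Let $E_W$ be the unitary propagator of $\mathcal L_0+\lambda uW$ on $m$ letters. Compare it, by Duhamel's formula, with the propagator that omits all pair potentials involving the three letters of $T$. Equations (A1)–(A3) give

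$$\|TE_W(t,s)h\|\le\|TE_3(t,s)h\|+\lambda B_m\|h\|.$$

With the dual of (A4) and $t_f=O(\lambda^{-2})$, this implies

$$\|TE_W(\cdot,s)h\|_{L^2_t}\le B_m\|h\|.\tag{A6}$$

Composing (A6) with its adjoint bounds the integral operator with kernel $TE_W(t,s)T'$ between any two time intervals. The same kind of bound holds when the kernel is restricted to $s<t$. To see this, decompose the triangle dyadically into $O(\Lambda)$ generations of rectangles, with disjoint sides within each generation. The remaining triangles have side at most one and contribute norm at most one.

Now divide $[0,t_f]$ into $\mathcal N$ equal windows $I$. On each window, write $v_m$ by Duhamel's formula relative to $E_W$. There are three terms.

- The initial value is controlled by (A6).
- The source $\lambda uA^\dagger v_{m-2}$ is a sum of polynomially many terms, each in the range of some $T'$. It is controlled by the retarded bound just proved, together with $\lambda|I|^{1/2}\le C$.
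- The source $\lambda uAv_{m+2}$ is controlled by (A6) and Minkowski's inequality.

With $T^0$ placing three letters on one site, we obtain

$$\|Tv_m\|_{L^2(I)}\le B_m\big(1+\lambda|I|^{1/2}\|T^0v_{m+2}\|_{L^2(I)}\big).$$

Summing the squares gives $X_m\le B_m(\mathcal N^{1/2}+\mathcal N^{-1/2}X_{m+2})$. The choice $\mathcal N=\lceil1+X_{m+2}\rceil$ yields

$$1+X_m\le B_m(1+X_{m+2})^{1/2}.$$

All $X_m$ are at most $t_f^{1/2}$. Iteration therefore gives $1+X_m\le\prod_{j\ge0}B_{m+2j}^{\,2^{-j}}$, which proves (A5).

**4. The approximate solution.** Freeze $\mathcal L_0$ at its current value and consider

$$u^2\int_0^\infty Ae^{-is\mathcal L_0}A^\dagger e^{is\mathcal L_0}\,ds.\tag{A7}$$

On one or two letters, any triple annihilated by $A$ contains two products of the splitting. By (A2), the integrand is then $O(s^{-3/2}\log^{3/2}s)$ in norm at large $s$, so the integral converges.

On one letter, (A7) is multiplication by the continuous function

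$$\mu_\pm(k_1,\tau)=\chi u^2\int_0^\infty ds\int dk_2dk_3\,e^{\pm isJ\Delta e},\qquad\operatorname{Re}\mu_\pm\ge0,$$

with momenta shifted by $F\tau$.

On two letters, (A7) preserves the space of operators $f[\phi]$, by translation and spin symmetry. The vector $A^\dagger f[\phi]=[D,f[\phi]]$ has four-letter amplitude proportional to $\Delta\phi$. Per site, its squared norm is $\chi^2\int|\Delta\phi|^2$, while that of $f[\phi]$ is $2\chi\|\phi\|^2$. Exchanging incoming and outgoing momenta removes the principal-value part. Hence (A7) equals $\kappa\,\mathcal C_\tau$ on this space.

Set $\mathcal M_2=\kappa\,\mathcal C_\tau$. For $m\ge4$, let $\mathcal M_m$ be the sum of $\mu_\pm$ over all letters.

Fix $\eta\in(0,1)$. Choose trigonometric polynomials $\mu^\eta_\pm$, continuous in $\tau$, such that

$$|\mu^\eta_\pm-\mu_\pm|\le\eta,\qquad\operatorname{Re}\mu^\eta_\pm\ge\operatorname{Re}\mu_\pm.$$

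Let $\mathcal M^\eta$ be the corresponding sum over letters, and let $E$ be the propagator generated by $\mathcal L_0-i\lambda^2\mathcal M^\eta$. The estimates of Step 2 apply to $E$, with constants depending on $\eta$.

Let $\phi^\eta$ be a Fourier truncation of $\mathcal S(\tau,0)\phi$. Take its order so high that $\phi^\eta(0)=\phi$, and that $\phi^\eta$ approximates the solution and satisfies its equation up to $\eta$ in $L^2$. With $M=2\lceil\Lambda^{1/2}\rceil$, define

$$g_2=\ell^{-3/2}f[\phi^\eta],\qquad g_m(t)=-i\lambda\int_0^tu\,E(t,s)A^\dagger g_{m-2}(s)\,ds\quad(m=4,6,\dots,M).$$

From here on, $\lesssim$ hides factors $\lambda^{-o(1)}$ at fixed $\eta$. Each induction step below loses at most $(M\Lambda)^C$, and $(M\Lambda)^{CM}=\lambda^{-o(1)}$.

Equation (A4) gives $\|g_m\|\lesssim1$. We next prove that, for $4\le m\le M$ and $s\le t$,

$$\|PE(t,s)g_m(s)\|\lesssim\lambda(1+t-s)^{-1/12}.\tag{A8}$$

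We work before antisymmetrization. The last splitting occurs at a time $s'\le s$ and turns a *parent* into three *children*. We call the other letters *old*. There are three cases.

*Two children.* Equations (A1) and (A2) give the bound $\lambda(1+t-s)^{-1/6}$.

*One child and one old letter.* Fix the final positions of all old letters. This fixes the final site $x$ of the selected child. Up to finite sums over letter types, the remaining wave function is

$$\lambda\int_0^sds'\sum_yG(x-y;t,s')\,h(s',y)\;E(t,s')\delta_y\otimes E(t,s')\delta_y .$$

The norm of $h(s')$, including the sum over old positions, is $\lesssim1$.

For two times $s',s''$, the Gram kernel in $y$ of the last two factors has norm at most one from $\ell^2$ to $\ell^2$. From $\ell^1$ to $\ell^\infty$ it has norm $\lesssim d(s',s'')^2$. By interpolation, its norm from $\ell^{4/3}$ to $\ell^4$ is $\lesssim d(s',s'')$. Also $\|Gh\|_{4/3}\le\|G\|_4\|h\|_2$. After summing over old positions, the squared norm is

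$$\lesssim\lambda^2\int_0^s\!\!\int_0^sd(t,s')^{3/4}\,d(s',s'')\,d(t,s'')^{3/4}\,ds'ds''\lesssim\lambda^2(1+t-s)^{-1/6},$$

by the Schur test and (A1).

*Two old letters.* This case requires $m\ge6$, and $P$ commutes with the splitting. Apply (A4) to the children and the induction hypothesis to $g_{m-2}$. Inserting the parent's propagator costs only a constant, because it has a bounded inverse. The result is

$$\lambda\Big(\int_0^s\lambda^2(1+t-s')^{-1/6}ds'\Big)^{1/2}\lesssim\lambda^{1+1/6}\lesssim\lambda(1+t-s)^{-1/12}.$$

This proves (A8).

**5. Recombination.** Put $S=\lambda^{-1/5}$. We claim that, for $t\ge S$ and $4\le m\le M$,

$$\|\lambda uAg_m+i\lambda^2\mathcal M_{m-2}\,g_{m-2}\|\lesssim\lambda^{2+1/60}.\tag{A9}$$

For $t<S$ the left side is $\lesssim\lambda^2$ by (A8), so this initial interval is negligible after integration.

Split $g_m(t)$ into an early and a late part, according to whether the last splitting occurred before or after $t-S$. Every term of $A$ and of $W$ contains a pair projector. By (A8), both operators map the early part to a vector of norm $\lesssim\lambda S^{-1/12}=\lambda^{1+1/60}$.

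In the late part, freeze the parameters and omit the damping. Use also

$$g_{m-2}(t-s)=e^{is\mathcal L_0}g_{m-2}(t)+O(\lambda^{1-o(1)}S),\qquad 0\le s\le S.$$

Up to an error $\lesssim\lambda^2S^2$, the late part becomes

$$-i\lambda u\int_0^Se^{-is\mathcal L_0}A^\dagger e^{is\mathcal L_0}\,ds\;g_{m-2}(t).$$

For $m=4$, applying $A$ gives (A7) truncated at $S$. The omitted tail of (A7) is $\lesssim S^{-1/6}$.

For $m\ge6$, normal order the product with $A$. The term in which $A$ annihilates all three children gives $\mathcal M_{m-2}$, with the same tail.

In every other term, $A$ annihilates an old letter. The children lie within distance $CS$ of their parent, up to an error $O(e^{-S})$. Such a term therefore requires two letters of $g_{m-2}(t)$ to lie within distance $CS$. By (A8), summed over offsets, that part of $g_{m-2}$ has norm $\lesssim\lambda S^{3/2}$. Its contribution to (A9) is $\lesssim\lambda^3S^{5/2}=\lambda^{5/2}$. This proves (A9).

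The pair potential is negligible when tested against a normalized exact solution:

$$\lambda\int_0^{t_f}|\langle v_m,Wg_m\rangle|\,dt\lesssim S^{-1/12}+\lambda S^4\lesssim\lambda^{1/60}.\tag{A10}$$

The first term comes from the early part. The late part has norm $\lesssim\lambda S$. Up to $O(e^{-S})$, it is supported on configurations with three letters within distance $CS$, and $W$ preserves this support. These configurations are covered by $m^3(CS)^6$ triple projectors. By (A5), the $L^2_t$ norm of $v_m$ on them is $\lesssim S^3$. Cauchy–Schwarz then gives the second term.

**6. Truncation and conclusion.** Put $j_m=2\operatorname{Re}\langle g_m,\mathcal M_mg_m\rangle$. Then $0\le j_m\le Cm\|g_m\|^2$, with $C$ independent of $\eta$. The equation for $g_m$, together with (A9) and $\operatorname{Re}\mu^\eta_\pm\ge\operatorname{Re}\mu_\pm$, gives

$$\frac{d}{d\tau}\|g_m\|^2\le j_{m-2}-j_m+\text{error},\qquad 4\le m\le M.$$

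The error is $\lesssim\lambda^{1/60}$ in $L^1_\tau$.

Multiply by $m^k$ and sum over $m$. Since $m[(m+2)^k-m^k]\le C_km^k$ and $j_2\le C$, Gronwall's inequality yields

$$\sup_\tau\sum_mm^k\|g_m\|^2\le C_k\tag{A11}$$

for every fixed $k$ and all sufficiently small $\lambda$. The constant $C_k$ does not depend on $\eta$. In particular, $\|g_M\|$ decays faster than every power of $1/\Lambda$.

Let $g=\sum_mg_m$ and $\mathcal R=i\dot g-[H_F,g]$. For a normalized exact solution $v$, the change of $\langle v,g\rangle$ is at most $\int|\langle v,\mathcal R\rangle|\,dt$. This integral has four kinds of contributions.

- The errors in (A9) and (A10) tend to zero.
- The errors from $\phi^\eta$ and from $\mathcal M^\eta-\mathcal M$ are at most $C\eta$, by (A11).
- The uncompensated damping at level $M$ contributes at most $CM\sup\|g_M\|\to0$.
- The term $\lambda uA^\dagger g_M$ contributes at most $C\lambda\int\|Av_{M+2}\|\,\|g_M\|\,dt$. By (A5) this is at most $\Lambda^C\sup\|g_M\|\to0$.

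Choose $v$ proportional to $\ell^{-3/2}f[\phi']$ at time $\tau/\lambda^2$. At that time only $g_2$ overlaps with $v$. At time zero, $g=\ell^{-3/2}f[\phi]$, so $\langle v,g\rangle$ is the exact correlation function. Letting $\lambda\to0$ and then $\eta\to0$ proves Theorem 1. ∎

*Appendix B: The collision operator—* Represent $\pi\delta(\Delta e)$ as $\int_0^\infty\cos(s\Delta e)\,ds$. By Step 4, $\mathcal C$ is then a norm-convergent integral. It is nonnegative by (2).

The diagonal terms of $|\Delta\phi|^2$ give multiplication by $\nu(k_1)=2\pi\int dk_2dk_3\,\delta(\Delta e)$, which is continuous. It is also strictly positive, because $k_3=k_1$ is a regular point of the energy shell whenever $\nabla e(k_2)\ne\nabla e(k_1)$.

At fixed $s$, the off-diagonal terms have bounded integral kernels, so their norm-convergent integral is compact. By Weyl's theorem, zero is an isolated eigenvalue of finite multiplicity.

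It remains to find the kernel; a general classification of collisional invariants is given in Ref. [15]. Write the incoming momenta as $q\pm p$. For a null vector $\phi$, the function $\phi(q+p)+\phi(q-p)$ depends, almost everywhere, only on $q$ and on $\sum_j\cos q_j\cos p_j$. As a distribution it is therefore annihilated by the divergence-free field

$$\cos q_2\sin p_2\,\partial_{p_1}-\cos q_1\sin p_1\,\partial_{p_2}.$$

In Fourier series this reads

$$\sum_x\hat\phi_x\,e^{iq\cdot x}\sin(p\cdot x)\,\big(x_1\cos q_2\sin p_2-x_2\cos q_1\sin p_1\big)=0.$$

Let $\hat e_j$ be the unit vectors. If $x_1\neq0$ and $x\ne\pm\hat e_1$, the mode $e^{iq\cdot(x-\hat e_2)+ip\cdot(x+\hat e_2)}$ receives a contribution only from $x_1\hat\phi_x$. Hence $\hat\phi_x=0$.

By cubic symmetry, $\phi=a_0+\sum_j(a_j\cos k_j+b_j\sin k_j)$. Substituting back gives $b_j=0$ and $a_1=a_2=a_3$. So the kernel is $\mathrm{span}\{1,e\}$, and $c_*<\infty$. ∎

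*Appendix C: Proof of Theorem 2—* We use the Lieb–Robinson bound for lattice fermions [16] in the following form. Fix a time and a local even operator. Restricting the Hamiltonian to a ball of radius $\varrho$ around the operator changes its evolution by $O(e^{-\varrho})$ in norm. This is uniform in the volume and in the on-site potentials.

Let $O$ conserve particle number and be supported in a ball of radius $\varrho$ around $x$. Let $\omega$ have filling $n(x/L)$, and let a semicolon denote a truncated correlation. At fixed $\lambda$,

$$\langle O\rangle=\omega(O)-\beta\,\omega\big(O;H(0)-V_xN\big)+O(\beta^2\varrho^8\|O\|).\tag{C1}$$

To prove this, Taylor expand in the terms of $H(0)-V_xN$ that touch the ball. Their total norm is $O(\varrho^4)$. Without them, the state factorizes and equals $\omega$ on the ball. Hopping across the boundary changes the particle number in the ball, so it does not contribute at first order. The second derivative is a third Duhamel cumulant, which Hölder's inequality for traces bounds as stated.

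Write $\Pi=i[H,V]=\sum_x\Pi_x$, so that $d\langle V\rangle/dt=\langle\Pi\rangle$. Each $\Pi_x$ is a local current multiplied by a bounded potential difference. The Lieb–Robinson bound extends (C1) to the evolved operator $\Pi_x(t)$.

The state $\omega$ is invariant under the dynamics. It carries no current, and its equal-time correlations between currents and densities vanish. Using $V=V(t)-\int_0^t\Pi(s)\,ds$, we obtain

$$\langle\Pi_x(t)\rangle=-\beta\,\omega\big(\Pi_x(t);J_0K+U_0D\big)+\beta\int_0^t\omega\big(\Pi_x(t);\Pi(s)\big)\,ds+O(\beta^2).\tag{C2}$$

As $L\to\infty$ with $x/L\to r$ in the interior of the cube, the Lieb–Robinson bound lets us replace the trap by the uniform force $\lambda^2F(r)$. Boundary sites contribute $o(L^3)$. A gauge transformation then gives $H_F$, with

$$\Pi=-\lambda^2J\,f[F\cdot\nabla e(\cdot+F\tau)].$$

By Cauchy–Schwarz, the $U_0D$ term in (C2) is $O(\beta\lambda^3)$ per site. It therefore vanishes after integration over $t_f$ as $\lambda\to0$. The same inequality justifies dominated convergence in the other terms.

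Condition (3) holds for almost every $r$. If it fails, all three $F_j$ are zeros of the nonzero entire function $\xi\mapsto\int_{\tau'}^\tau Je^{i\xi s}ds$, for some $\tau'<\tau$. At a zero of order $k$, the real or imaginary part of the $(k-1)$th derivative has a simple zero. By the implicit function theorem, each $F_j$ thus lies on one of countably many $C^1$ graphs over $(\tau',\tau)$. The exceptional vectors $F$ lie on countably many two-dimensional surfaces, which have measure zero.

We may therefore apply Theorem 1. After shifting momenta back by $F\tau$, the two remaining terms of (C2) combine into Duhamel's formula for (4). The change of potential energy per site and per unit $\tau$ is

$$2\beta\chi J\,\langle F\cdot\nabla e,\phi\rangle=12\beta\chi J\dot\Theta .$$

The equality follows by testing (4) against $e$. Integrating and dividing by (1) gives (5). ∎

*Appendix D: Proof of Theorem 3—* The function $\phi-Je$ starts at zero and evolves under a contraction with source $-\dot Je$. Since $\|e\|^2=6$,

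$$|\Theta-J|\le J_0-J.\tag{D1}$$

This proves (b), because $\int J\,d\Theta=J_f\,\Delta\Theta$ during a hold.

Next, write $\int J\,d\Theta=J_f(\Theta_f-J_0)-\int(\Theta-J_0)\,dJ$. By (D1), $-2(J_0-J)\le\Theta-J_0\le0$, and hence

$$-(J_0^2-J_f^2)\le\int J\,d\Theta\le0.\tag{D2}$$

For a second bound, put $\zeta=\phi-J_0e$ and $y^2=\langle\zeta,\mathcal C\zeta\rangle$. Cubic symmetry and Cauchy–Schwarz give $|\langle F\cdot\nabla e,\zeta\rangle|\le\sqrt{c_*}\,|F|\,y$. Testing (4) against $\zeta$ yields

$$\tfrac12\frac{d}{d\tau}\|\zeta\|^2+\kappa y^2\le(J_0-J_f)\sqrt{c_*}\,|F|\,y .$$

It follows that

$$\int\kappa y^2d\tau\le6(J_0-J_f)^2\mathcal A.\tag{D3}$$

Since $6\dot\Theta=\langle F\cdot\nabla e,\zeta\rangle$, Cauchy–Schwarz gives $|\int J\,d\Theta|\le J_0(J_0-J_f)\mathcal A$. Together with (D2), this proves (a).

For (c), measure time in units of the stretched ramp. Equation (4) becomes

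$$\varepsilon\,\partial_\tau\phi+F\cdot\nabla_k(\phi-Je)=-\varepsilon^{-1}\kappa\,\mathcal C\phi .$$

The mean of $\phi$ stays zero, so we can write $\phi=\Theta e+\varepsilon\xi$ with $\xi\perp\{1,e\}$. By (D3) and the spectral gap, $\xi$ is bounded in $L^2(d\tau\,dk)$. Moreover, $6\dot\Theta=\langle F\cdot\nabla e,\xi\rangle$.

Along a subsequence, $\xi$ therefore converges weakly and $\Theta$ converges uniformly. Testing the equation against smooth functions gives, in the limit,

$$\kappa\,\mathcal C\xi=-(\Theta-J)\,F\cdot\nabla e .$$

This implies (7). Its solution is unique, so the whole family converges. The bound (D2) allows us to pass to the limit in (5).

For (d), the collisionless solution is

$$\Theta-J=-\frac13\sum_j\int_0^\tau\dot J(s)\cos\frac{F_j(\tau-s)}{\varepsilon}\,ds .$$

By the Riemann–Lebesgue lemma, this tends to zero for almost every $r$. Dominated convergence gives $Q\to1$. ∎
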